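\documentclass[11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{question*}{Question}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}

\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Zbar}{\overline{\Z}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Qab}{\Q^{\rm ab}}
\newcommand{\mup}{\mu_{p^\infty}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
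\newcommand{\Frob}{{\rm Frob}}
\newcommand{\Art}{{\rm Art}}
\newcommand{\diag}{{\rm diag}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{Hecke fields of Hida families in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hida families on a definite unitary group in $n$ variables whose Hecke fields stay bounded over $\mathbf{Q}(\mu_{p^\infty})$ as the nebentypus varies. They are exactly the families whose Galois representation is potentially abelian. On every other family, the operator $U_p$ is transcendental over the field generated by the diamond operators, and its eigenvalues have unbounded degree, even over $\mathbf{Q}^{\rm ab}$, on every Zariski dense set of points of a fixed weight. This extends Hida's horizontal theorem from $\mathrm{GL}_2$ to all $n$. We also prove a finiteness theorem for ordinary forms whose nebentypus moves along a line. No hypothesis on the residual representation is needed.
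\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$. As the nebentypus of a $p$-ordinary automorphic form becomes more ramified, its Hecke field grows for a trivial reason, namely the presence of $p$-power roots of unity. We ask when there is no other reason.

\begin{question*}
For which Hida families do the Hecke fields of the members of a fixed weight have bounded degree over $\Q(\mup)$?
\end{question*}

For $\GL_2$, Hida's \emph{horizontal theorem} says that these are the families with complex multiplication; see \cite{Hida11} for elliptic modular forms and \cite{Hida14a,Hida16} for Hilbert modular forms. Hida also studied the transcendence of Hecke operators over the diamond operators \cite{Hida14b}, and Stubley \cite{Stubley} applied the horizontal theorem to forms of weight one. In higher rank, the results known to us, such as \cite{ShinTemplier,KWY,SakugawaSugiyama}, concern the degrees of Hecke fields over $\Q$, and they do not address the question. We answer it for definite unitary groups in any number of variables.

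Let $F/F^+$ be a CM extension in which the places above $p$ split, and let $G/F^+$ be a totally definite unitary group in $n\ge 2$ variables. We work in the standard setting of \cite{Geraghty}, recalled in \S\ref{HeckeAlgebra}. Let $E$ be a large finite extension of $\Q_p$ with ring of integers $\OO$. Fix a tame level. The ordinary Hecke algebra $\T$ is finite over $\Lambda=\OO[[D_1]]$, where $D_1\cong\Z_p^{n[F^+:\Q]}$ is a group of diamond operators. A \emph{Hida family} is a quotient $\I$ of $\T$ by a minimal prime; we take $E$ so large that $\I\otimes_\OO\Qpbar$ is a domain. It carries a semisimple $n$-dimensional representation $\rho_\I$ of $G_F$. We say that $\I$ has \emph{complex multiplication} (CM) if the restriction of $\rho_\I$ to some open subgroup is a sum of characters.

An arithmetic point $x$ of $\T$ has a weight, a nebentypus (a character of $D_1$ of finite order) and a Galois representation $\rho_x$. Its \emph{Hecke field} $\Q(x)$ is generated by its eigenvalues at the split unramified places together with $U_p(x)$. Here $U_p$ is the normalized operator attached to $\diag(p^{n-1},\dots,p,1)$.

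\begin{thm}\label{Main}
Let $\I$ be a Hida family and let $\lambda$ be a dominant weight. The following are equivalent.
\begin{enumerate}
\item[(a)] The family $\I$ has CM.
\item[(b)] The element $U_p\in\I$ is algebraic over the fraction field of the abstract group algebra $E[D_1]$.
\item[(c)] The degree of $\Q(\mup)\Q(x)$ over $\Q(\mup)$ is bounded as $x$ runs over all arithmetic points of $\I$ of weight $\lambda$.
\item[(d)] The degree of $U_p(x)$ over $\Qab$ is bounded on some Zariski dense set of arithmetic points of $\I$ of weight $\lambda$.
\end{enumerate}
Suppose that $\I$ does not have CM, and fix $d$. Then only a proportion $O(p^{-m})$ of the characters of $D_1$ of order dividing $p^m$ occur as the nebentypus of a point $x$ of $\I$ of weight $\lambda$ with $[\Qab(U_p(x)):\Qab]\le d$.
\end{thm}

One cannot expect the last set of points to be finite, since twisting by a character of finite order does not change degrees over $\Qab$. We do obtain finiteness when the nebentypus moves along a line. A weight $\kappa=(\kappa_\tau)_\tau$ is a collection of $n$-tuples of integers, and it defines a character of $D_1$. If this character is nontrivial, its image is isomorphic to $\Z_p$ whenever $p$ splits completely in $F$ or $\kappa_\tau$ is independent of $\tau$.

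\begin{thm}\label{Lines}
Let $\lambda$ and $\kappa$ be dominant weights with $\kappa(D_1)\cong\Z_p$. Suppose that, for some $\tau$, no integer occurs more than $n_0$ times in $\kappa_\tau$. Fix $d$, and consider the arithmetic points $x$ of $\T$ of weight $\lambda$ whose nebentypus factors through $\kappa(D_1)$ and for which $[\Qab(U_p(x)):\Qab]\le d$. For all but finitely many of them, the restriction of $\rho_x$ to some open subgroup is a sum of representations of dimension at most $n_0$.
\end{thm}

Thus if some $\kappa_\tau$ is nonconstant, only finitely many of these $\rho_x$ are irreducible on every open subgroup. If some $\kappa_\tau$ is strictly decreasing, all but finitely many are potentially abelian.

Hida's method is to place the values of a Frobenius eigenvalue in finitely many classes modulo roots of unity, and then to apply a rigidity lemma for power series. Weil $q$-numbers of a given weight do fall into finitely many such classes inside a \emph{fixed} finite extension of $\Q(\mup)$. The next example shows that a bound on the degree alone does not imply this. We therefore argue differently, even for $n=2$.

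\begin{example}\label{WeilExample}
Let $q$ be a prime. For $\xi\in\mup$, let $\alpha_\xi$ be a root of $Y^2-(\xi+\xi^{-1})Y+q$. This is a Weil $q$-number of weight one, of degree at most two over $\Q(\mup)$, and all its conjugates have real part in $[-1,1]$. Now fix a Weil $q$-number $\alpha$ of weight one. As the order of a root of unity $\eta$ grows, the conjugates of $\eta\alpha$ become dense in the circle of radius $\sqrt q>1$. Hence each class modulo roots of unity contains only finitely many of the infinitely many numbers $\alpha_\xi$.
\end{example}

\begin{remark}
The proofs do not use the Ramanujan conjecture or any hypothesis on the image of $\rho_\I$. They give no rate of growth for the degrees. They also say nothing about a formal subtorus of weight space in which the algebraic weights are not dense.
\end{remark}

\subsection*{Sketch of the proof}
The main implication is from (d) to (a). A cyclotomic integer with bounded conjugates is a short sum of roots of unity. Combining this with Monsky's theorem on the zeros of $p$-adic power series, we find that $U_p$ is algebraic over $E[D_1]$. The resulting equation bounds the Hecke fields in every weight, and so each Hecke operator $a_w$ is algebraic over $E[D_1]$ too. The use of short sums, and the passage from one weight to another, follow ideas of Stubley \cite{Stubley} for $\GL_2$. Bounding a Hecke field by counting ordinary Galois conjugates goes back to \cite{Hida11}, and the link between Hida's rigidity lemma and Manin--Mumford for formal tori is due to Serban \cite{Serban}.

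Example \ref{WeilExample} indicates that nothing more can be learned from one place $w$ in one weight, and two new steps are needed. First, we compare the minimal polynomial of $a_w$ in different weights. This shows that each element of $D_1$ occurring in it comes from Weil numbers in a number field independent of $w$. So the number of such elements is bounded independently of $w$, and by Chebotarev's theorem a bound of the same kind holds for every trace of $\rho_\I$. Second, we show that if $\rho_\I$ is not potentially abelian, then long words involving $p$-adic powers of an inertia element violate this bound.

In \S2 we prove the statements that involve only finite extensions of Iwasawa algebras. In \S3 we apply them to Hecke algebras and deduce both theorems.

\subsection*{Notation and Conventions}
We regard $\Qbar$ as a subfield of $\Qpbar$, and $\Zbar$ is the ring of algebraic integers. The \emph{house} of an algebraic number is the largest absolute value of its complex conjugates. A \emph{complex conjugation} is an element of $\Gal(\Qbar/\Q)$ induced by conjugation under some embedding of $\Qbar$ in $\C$. We write $G_M$ for the absolute Galois group of a field $M$ and $\epsilon$ for the $p$-adic cyclotomic character. Frobenius elements are geometric, and the Artin map sends uniformizers to them.

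Let $\Gamma\cong\Z_p^r$, written multiplicatively. For a ring $A$, we write $A[\Gamma]$ for the group algebra of the abstract group $\Gamma$, with basis $[\gamma]$. If $A$ is a field and $\Gamma_0$ is any subgroup of $\Gamma$, then $A(\Gamma_0)$ is the fraction field of $A[\Gamma_0]$. The natural map $\OO[\Gamma]\to\OO[[\Gamma]]$ is injective. Characters of $\Gamma$ are continuous, but subgroups are not assumed closed unless we say so.

\section{Exponential Elements}

\subsection{Preliminaries}
We need three classical theorems on roots of unity.

\begin{thm}\label{Classical}
\leavevmode
\begin{enumerate}
\item[(i)] {\rm (Loxton \cite{Loxton})} For every $H$ there is a $B$ such that every algebraic integer in $\Qab$ of house at most $H$ is a sum of at most $B$ roots of unity.
\item[(ii)] {\rm (Mann \cite{Mann})} Suppose that $\sum_{i=1}^m\pm\xi_i=0$, where the $\xi_i$ are roots of unity and no proper nonempty subsum vanishes. Then the order of each $\xi_i/\xi_j$ divides the product of the primes up to $m$.
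\item[(iii)] {\rm (Monsky \cite[Lemma 1.5, Theorem 2.6]{Monsky})} Let $\Gamma\cong\Z_p^r$ and let $\OO'$ be the ring of integers of a finite extension of $\Q_p$. The characters of finite order at which a given element of $\OO'[[\Gamma]]$ vanishes form a finite union of sets $\{\chi:\chi|_C=\eta\}$, where $C\subseteq\Gamma$ is a closed subgroup and $\eta$ is a character of $C$ of finite order.
\end{enumerate}
\end{thm}

\begin{lem}\label{ShortSums}
Given $H$ and $f$, there are $B$ and $N$ with the following property. Let $b\in\Qab$ be an algebraic integer of house at most $H$ and of degree at most $f$ over $\Q_p(\mup)$. Then $b$ is a sum of at most $B$ elements of $\mu_N\cdot\mup$.
\end{lem}

\begin{proof}
Write $b=\sum\xi_i$ with as few roots of unity as possible. By Theorem \ref{Classical}(i) there are at most $B$ of them, and by minimality no nonempty subsum vanishes. Let $\phi$ be the automorphism of $\Qab$ which fixes $\mup$ and raises roots of unity of order prime to $p$ to the power $p^{f!}$. The hypothesis on the local degree gives $\phi(b)=b$.

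Split the relation $\sum\xi_i-\sum\phi(\xi_i)=0$ into minimal vanishing subsums. Each contains terms from both sums. Let $N_0$ be the product of the primes up to $2B$. By Theorem \ref{Classical}(ii), $\phi$ permutes the set $\{\xi_i^{N_0}\}$, so $\phi^{B!}$ fixes it pointwise. We may take $N=N_0(p^{f!B!}-1)$.
\end{proof}

\subsection{Minimal polynomials over the group algebra}\label{MinPoly}
For the rest of this section we make the following assumption.

\begin{assumption}\label{Assumption}
The group $\Gamma$ is isomorphic to $\Z_p^r$. The ring $\I$ is a domain which contains $\OO[[\Gamma]]$ and is finite over it, and $\I\otimes_\OO\Qpbar$ is a domain. We let $\Omega$ be an algebraic closure of $\Frac(\I\otimes_\OO\Qpbar)$, and we put $R=[\Frac\I:\Frac\Z_p[[\Gamma]]]$.
\end{assumption}

A \emph{point} is a continuous $\OO$-algebra map $x:\I\to\Qpbar$, written $a\mapsto a(x)$. A set of points is \emph{dense} if no nonzero element of $\I\otimes_\OO\Qpbar$ vanishes on it. If a finite union of sets is dense, then so is one of them. For a character $\nu:\Gamma\to\OO^\times$, let $X_\nu$ be the set of points $x$ with $x|_\Gamma=\nu\zeta_x$ for some character $\zeta_x$ of finite order. Every such character occurs as a $\zeta_x$. Every nonzero element of $\I\otimes_\OO\Qpbar$ divides a nonzero element of $\OO[[\Gamma]]$, so $X_\nu$ is dense.

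\begin{definition}
An element $a\in\I$ is \emph{exponential} if it is integral over $\OO[\Gamma]$. The ring $\OO[\Gamma]$ is a directed union of Laurent polynomial rings, so it is integrally closed. Hence the minimal polynomial of an exponential element $a$ over $E(\Gamma)$ has the form
$$P_a=\sum_{i,\gamma}c_{i,\gamma}[\gamma]Y^i,\qquad c_{i,\gamma}\in\OO.$$
The \emph{support} of $a$ is the finite set of $\gamma$ such that $c_{i,\gamma}\ne0$ for some $i$. For $\nu$ as above we put
$$P_a^\nu=\sum_{i,\gamma}c_{i,\gamma}\nu(\gamma)[\gamma]Y^i.$$
By the \emph{coefficients} of $P_a^\nu$ we mean the scalars $c_{i,\gamma}\nu(\gamma)$.
\end{definition}

Replacing the map $\Gamma\to\I^\times$ by $\gamma\mapsto\nu(\gamma)^{-1}[\gamma]$ does not change $R$ or the subring $\OO[\Gamma]$. It reduces statements about $X_\nu$ and $P_a^\nu$ to the case of trivial $\nu$. Expanding in an $E$-basis of $\Qpbar$ shows that $P_a$ is also the minimal polynomial of $a$ over $\Qpbar(\Gamma)$. For $Q\in\Qpbar[\Gamma][Y]$ and a character $\zeta$, let $Q(\zeta,Y)$ be the result of substituting $\zeta(\gamma)$ for $[\gamma]$. Then $P_a^\nu(\zeta_x,a(x))=0$ for all $x\in X_\nu$, and
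\begin{equation}\label{Divides}
Q(\zeta_x,a(x))=0\text{ on a dense subset of }X_\nu\quad\Longrightarrow\quad P_a^\nu\text{ divides }Q.
\end{equation}

The following criterion is our source of exponential elements.

\begin{prop}\label{Criterion}
Let $a\in\I$. Suppose that, for all $x$ in a dense set $\Sigma\subseteq X_\nu$, the value $a(x)$ is an algebraic integer of house at most $H$ and of degree at most $d$ over $\Qab$. Then $a$ is exponential, $\deg P_a\le dR$, and the coefficients of $P_a^\nu$ are algebraic integers.
\end{prop}

\begin{proof}
We may assume that $\nu$ is trivial. Let $\Phi\in\Z_p[[\Gamma]][Y]$ be the minimal polynomial of $a$ over $\Frac\Z_p[[\Gamma]]$. It is monic of degree at most $R$, so $a(x)$ has degree at most $R$ over $\Q_p(\mup)$ for $x\in\Sigma$. The coefficients of the minimal polynomial of $a(x)$ over $\Qab$ lie in $\Q(a(x))\cap\Qab$, and they are algebraic integers of house at most $(1+H)^d$. Lemma \ref{ShortSums} expresses them as sums of boundedly many elements of $\mu_N\cdot\mup$. These sums have finitely many possible shapes. After shrinking $\Sigma$ to a dense subset, there is therefore one polynomial
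$$Q\in\Z[\mu_N][Z_1,\dots,Z_m][Y],$$
monic of degree at most $d$ in $Y$, such that for each $x\in\Sigma$ we have $Q(\xi_x,a(x))=0$ for some $\xi_x\in\mup^m$.

Regard $Z_1,\dots,Z_m$ as the standard generators of $\Z_p^m$, and put $\widetilde\Gamma=\Gamma\times\Z_p^m$. The resultant of $\Phi$ and $Q$ in $Y$ lies in $\Z_p[\mu_N][[\widetilde\Gamma]]$, and it vanishes at the characters $(\zeta_x,\xi_x)$. By Theorem \ref{Classical}(iii), after shrinking $\Sigma$ again, these characters lie in one set $\{\chi:\chi|_C=\eta\}$ on which the resultant vanishes. If $\gamma\in C\cap\Gamma$, then $[\gamma]-\eta(\gamma)$ vanishes on $\Sigma$. Hence $C\cap\Gamma=1$.

We can therefore extend $\eta$ to a character of $\widetilde\Gamma$ of finite order which is trivial on $\Gamma$. We can also choose a $\Q_p$-linear retraction of $\widetilde\Gamma\otimes_{\Z_p}\Q_p$ onto $\Gamma\otimes_{\Z_p}\Q_p$ which kills $C$. It restricts to a map $\pi$ from $\widetilde\Gamma$ onto a lattice $\Gamma'$ containing $\Gamma$ with finite index. Consider the homomorphism
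$$\theta:\Z_p[\mu_N][[\widetilde\Gamma]]\longrightarrow\Z_p[[\Gamma']]\otimes_{\Z_p}\Qpbar,\qquad [g]\longmapsto\eta(g)[\pi(g)].$$
It is the identity on $\Z_p[[\Gamma]]$. For every character $\chi$ of $\Gamma'$ of finite order, $\eta\cdot(\chi\circ\pi)$ restricts to $\eta$ on $C$. So $\theta$ kills the resultant.

Embed the target of $\theta$ in $\Omega$ over $\Z_p[[\Gamma]]\otimes\Qpbar$. Then $\Phi$ and $\theta(Q)\in\Zbar[\Gamma'][Y]$ have a common root in $\Omega$. Some automorphism of $\Omega$ over $\Frac\Z_p[[\Gamma]]$ carries this root to $a$. It multiplies each $[\gamma']$, for $\gamma'\in\Gamma'$, by a root of unity, so it preserves $\Zbar[\Gamma']$. Thus $a$ is a root of a monic polynomial of degree at most $d$ over $\Zbar[\Gamma']$. In particular $a$ is integral over $\Z[\Gamma]$, and so are all the roots of $P_a$. The integral closure of $\Z[\Gamma]$ in $E[\Gamma]$ is $(\Zbar\cap E)[\Gamma]$, because integral closure commutes with adjoining variables and with localization. This proves the first and last assertions.

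Let $P'$ be the minimal polynomial of $a$ over $\Qpbar(\Gamma')$, so that $\deg P'\le d$. Put $L=\Frac(\Z_p[[\Gamma]]\otimes\Qpbar)$. The Galois group of $\Qpbar(\Gamma')/\Qpbar(\Gamma)$ consists of the twists by characters of $\Gamma'/\Gamma$. These twists also act on $\Z_p[[\Gamma']]\otimes\Qpbar$, so they are all induced by $\Gal(\Omega/L)$. The stabilizer of $a$ in $\Gal(\Omega/L)$ has index at most $R$ and fixes $P'$. Hence $P'$ has at most $R$ conjugates over $\Qpbar(\Gamma)$, and $\deg P_a\le dR$.
\end{proof}

There is an easy converse.

\begin{lem}\label{Converse}
Suppose that $a\in\I$ takes algebraic values on $X_\nu$. If $a$ is algebraic over $E(\Gamma)$, then the degree of $a(x)$ over $\Q(\mup)$ is bounded on a dense subset of $X_\nu$. If $a$ is exponential, it is bounded on all of $X_\nu$.
\end{lem}

\begin{proof}
There is a nonzero $Q\in E[\Gamma][Y]$ with $Q(\zeta_x,a(x))=0$ on $X_\nu$. The numbers $\zeta_x(\gamma)$ and $a(x)$ are algebraic, so this relation persists when we apply a $\Qbar$-linear map $\Qpbar\to\Qbar$ to the scalar coefficients of $Q$. We may thus assume that they lie in a number field $K$. Then $a(x)$ has degree at most $[K:\Q]\deg Q$ over $\Q(\mup)$ wherever the leading coefficient of $Q(\zeta_x,Y)$ is nonzero. If $a$ is exponential, we start with $Q=P_a^\nu$ and use a linear map sending $1$ to $1$, so that $Q$ stays monic.
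\end{proof}

We next see how $\Gal(\Qbar/\Q)$ acts on minimal polynomials.

\begin{lem}\label{Conjugation}
Let $a$ and $b$ be exponential elements such that $P_a^\nu$ and $P_b^\nu$ have algebraic coefficients. Let $\sigma\in\Gal(\Qbar/\Q)$ act on $\mup$ by $\xi\mapsto\xi^u$. Suppose that $\sigma(a(x))=b(x)$ on a dense subset of $X_\nu$. Then $P_b^\nu=\sigma_*P_a^\nu$, where $\sigma_*(c[\gamma]Y^i)=\sigma(c)[\gamma^u]Y^i$.
\end{lem}

\begin{proof}
Applying $\sigma$ to $P_a^\nu(\zeta_x,a(x))=0$ gives $(\sigma_*P_a^\nu)(\zeta_x,b(x))=0$ on the dense subset. By \eqref{Divides}, $P_b^\nu$ divides $\sigma_*P_a^\nu$. The same argument for $\sigma^{-1}$ shows that these monic polynomials have the same degree.
\end{proof}

\begin{lem}\label{FieldOfDefinition}
Let $\mathcal S$ be a possibly infinite set of exponential elements $a$ such that $P_a^\nu$ has algebraic coefficients. Suppose that for every $x\in X_\nu$ the values $a(x)$, for $a\in\mathcal S$, together generate an extension of $\Q(\mup)$ of degree at most $d$. Then a single number field contains the coefficients of all the $P_a^\nu$.
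\end{lem}

\begin{proof}
Let $K\subseteq E\cap\Qbar$ be the field generated by these coefficients. Take $\sigma_0,\dots,\sigma_d$ in $\Gal(\Qbar/\Q(\mup))$. For each $x\in X_\nu$, two of them agree on all the values $a(x)$. One pair $\sigma_i,\sigma_j$ does so for a dense set of $x$. By Lemma \ref{Conjugation}, $\sigma_i^{-1}\sigma_j$ fixes $K$. It follows that
$$[K:K\cap\Q(\mup)]=[K(\mup):\Q(\mup)]\le d.$$
Since $p$ is totally ramified in $\Q(\mup)$, the field $E\cap\Q(\mup)$ has degree at most $[E:\Q_p]$ over $\Q$. So $K$ is a number field.
\end{proof}

\subsection{Representations with traces of bounded support}
Let $\mathcal G$ be a profinite group and let $\rho:\mathcal G\to\GL_n(\Omega)$ be a semisimple representation whose trace is a continuous function $\mathcal G\to\I$. Suppose that there is an element $g_0\in\mathcal G$ whose eigenvalues have the form
\begin{equation}\label{Eigenvalues}
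\alpha_i=c_i[\gamma_i],\qquad \gamma_i\in\Gamma,\quad c_i\in1+p\OO,\quad c_1,\dots,c_n\text{ pairwise distinct}.
\end{equation}
The group $1+p\OO$ is torsion-free, so every positive power of $\rho(g_0)$ has distinct eigenvalues. Choose a basis in which $\rho(g_0)=\diag(\alpha_1,\dots,\alpha_n)$, and write $h_{ij}$ for the entries of $\rho(h)$. The projector onto the $i$th basis vector is
$$e_i=\prod_{l\ne i}\frac{\rho(g_0)-\alpha_l}{\alpha_i-\alpha_l},$$
and $h_{ii}=\tr(e_i\rho(h))$. So there is a nonzero $\delta\in\I$ such that each function $h\mapsto\delta h_{ii}$ is continuous with values in $\I$. For $z\in\Z_p\subset\widehat\Z$, the matrix $\rho(g_0^z)$ commutes with $\rho(g_0)$ and is therefore diagonal. By continuity its $i$th entry is $c_i^z[\gamma_i^z]$.

\begin{prop}\label{Words}
Suppose that there is a $B$ such that, for every $g\in\mathcal G$, the trace of $\rho(g)$ is algebraic over $E(\Gamma_g)$ for some subgroup $\Gamma_g\subseteq\Gamma$ generated as an abstract group by $B$ elements. Suppose that no element of $\Gamma$ occurs more than $n_0$ times among the $\gamma_i$. Then the restriction of $\rho$ to some open normal subgroup is a sum of representations of dimension at most $n_0$.
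\end{prop}

\begin{proof}
Choose an open normal subgroup $\mathcal H$ on which none of the functions $h_{ii}$ has a zero. The representation $\rho|_{\mathcal H}$ is semisimple. Since $\mathcal H$ contains a power of $g_0$, each irreducible summand is spanned by basis vectors. Suppose that the $i$th and $j$th basis vectors lie in the same summand, and that $\gamma_i\ne\gamma_j$. It suffices to derive a contradiction. By Burnside's theorem there are $h,h'\in\mathcal H$ with $h_{ij}\ne0$ and $h'_{ji}\ne0$.

Put $s=B+1$. For $z\in\Z_p^{2s}$ consider the word
$$g(z)=g_0^{z_1}\,h\,g_0^{z_2}\,h'\cdots g_0^{z_{2s-1}}\,h\,g_0^{z_{2s}}\,h'.$$
For $I=(i_1,\dots,i_{2s})\in\{1,\dots,n\}^{2s}$, put $c_I(z)=\prod_tc_{i_t}^{z_t}$ and $\gamma_I(z)=\prod_t\gamma_{i_t}^{z_t}$, and let
$$b_I=h_{i_1i_2}h'_{i_2i_3}\cdots h_{i_{2s-1}i_{2s}}h'_{i_{2s}i_1}=\tr\bigl(e_{i_1}\rho(h)e_{i_2}\rho(h')\cdots e_{i_{2s}}\rho(h')\bigr).$$
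Each $b_I$ is an $E(\Gamma)$-linear combination of traces of $\rho$. So there is a finitely generated subgroup $\Gamma_0\subseteq\Gamma$, independent of $z$, such that all the $b_I$ are algebraic over $E(\Gamma_0)$. Write $I\sim J$ if $\gamma_{i_t}=\gamma_{j_t}$ for all $t$. Then
\begin{equation}\label{TraceOfWord}
\tr\rho(g(z))=\sum_{I/\sim}\beta_I(z)[\gamma_I(z)],\qquad\text{where}\quad\beta_I(z)=\sum_{J\sim I}b_Jc_J(z).
\end{equation}

Let $I_0=(i,\dots,i)$. For $1\le t\le s$, let $I_t$ be obtained from $I_0$ by putting $j$ in position $2t$. All of $b_{I_0},\dots,b_{I_s}$ are nonzero. The characters $c_J$ of $\Z_p^{2s}$ remain pairwise distinct on every open subgroup, so they are linearly independent on every nonempty open set. Each $\beta_I$ is a continuous function to a finite-dimensional $E$-vector space. Hence each $\beta_{I_t}$ is nonzero on a dense open set, and there is a product of open discs on which none of $\beta_{I_0},\dots,\beta_{I_s}$ has a zero.

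Let $\Xi$ be the abstract subgroup generated by $\gamma_1,\dots,\gamma_n$. Given a countable subgroup of $\Gamma$, there are only countably many $y\in\Z_p$ such that it contains $\gamma^y$ for some $\gamma\in\Xi\smallsetminus\{1\}$. Choosing coordinates one at a time, we find $z$ in our product of discs such that
$$\Xi^{2s}\longrightarrow\Gamma/\Gamma_0,\qquad(\xi_t)_t\longmapsto\prod_t\xi_t^{z_t}$$
is injective. The monomials $[\gamma_I(z)]$ in \eqref{TraceOfWord} are then linearly independent over the algebraic closure of $E(\Gamma_0)$. Moreover the $s$ elements
$$\gamma_{I_t}(z)/\gamma_{I_0}(z)=(\gamma_j/\gamma_i)^{z_{2t}},\qquad 1\le t\le s,$$
are linearly independent in $(\Gamma/\Gamma_0)\otimes_\Z\Q$. Since $s>B$, there is a homomorphism of abstract groups $\ell:\Gamma\to\Q$ which kills $\Gamma_0$ and $\Gamma_{g(z)}$ but does not kill all these elements.

The rule $\partial[\gamma]=\ell(\gamma)[\gamma]$ defines an $E$-linear derivation of $E(\Gamma)$, which extends uniquely to its algebraic closure. It kills $\tr\rho(g(z))$ and every $\beta_I(z)$. Applying it to \eqref{TraceOfWord} gives
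$$\sum_{I/\sim}\ell(\gamma_I(z))\,\beta_I(z)\,[\gamma_I(z)]=0.$$
By linear independence, $\ell(\gamma_{I_t}(z))=0$ for $0\le t\le s$. This contradicts the choice of $\ell$.
\end{proof}

\section{Hida Families}

\subsection{The ordinary Hecke algebra}\label{HeckeAlgebra}
We follow \cite[\S2]{Geraghty}. Let $F$ be an imaginary CM field with complex conjugation $c$ and maximal totally real subfield $F^+$. Assume that $F/F^+$ is unramified at all finite places and split at the places above $p$. Let $G/F^+$ be a unitary group in $n$ variables for $F/F^+$, quasi-split at the finite places and compact at the infinite ones. At a split place $v=ww^c$ we have an isomorphism $\iota_w:G(F^+_v)\cong\GL_n(F_w)$. For each $v\mid p$ choose a place $\tilde v$ of $F$ above it, and identify $G(F_v^+)$ with $\GL_n(F_{\tilde v})$. We assume that $E$ contains every conjugate of $F$.

Let $D$ be the diagonal torus of $\prod_{v\mid p}\GL_n(F_{\tilde v})$, and let $D_1$ be the subgroup of elements congruent to $1$ modulo $p$. For $y\in F_{\tilde v}^\times$, let $t_{v,i}(y)\in D$ have $y$ as its $i$th entry at $v$ and $1$ as all other entries. A \emph{dominant weight} is a collection $\lambda$ of integers $\lambda_{\tau,1}\ge\dots\ge\lambda_{\tau,n}$, where $\tau$ runs over the embeddings $F\to E$ that induce one of the places $\tilde v$. We put $\|\lambda\|=\max|\lambda_{\tau,i}|$, and we regard $\lambda$ as the character
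$$\lambda(t)=\prod_{\tau}\prod_{i=1}^n\tau(t_i)^{-\lambda_{\tau,n+1-i}}$$
of $D$, where $t_i$ is taken at the place induced by $\tau$. It maps $D_1$ into $1+p\OO$. Let $W_\lambda$ be the tensor product over $\tau$ of the irreducible representations of $\GL_n$ of highest weights $\lambda_\tau$.

Fix a tame level $K^p=\prod_{v\nmid p}K_v$. Let $S$ be a finite set of places of $F^+$, containing those above $p$, outside which $K_v$ is hyperspecial and equal to $\iota_w^{-1}\GL_n(\OO_{F_w})$ when $v$ splits. For $m\ge1$, let $K(m)$ be the product of $K^p$ and the groups of integral matrices at the places $\tilde v$ which are upper triangular unipotent modulo $p^m$. Let $S_\lambda(m)$ be the space of functions
$$f:G(F^+)\backslash G(\A_{F^+}^\infty)\to W_\lambda(\Qpbar),\qquad f(gk)=k_p^{-1}f(g)\quad\text{for }k\in K(m).$$
For split $w$ not above $S$, let $T_w^{(j)}$ be the double coset operator of $\iota_w^{-1}\diag(\varpi_w1_j,1_{n-j})$, and abbreviate $a_w=T_w^{(1)}$. For $t\in D$ whose entries have nonincreasing valuations at each $v$, let $U_t=\lambda(t)[K(m)tK(m)]$. These operators commute. We write $U_p$ for $U_t$ when $t=\diag(p^{n-1},\dots,p,1)$ at every $v$. An eigenform is \emph{ordinary} if its $U_p$-eigenvalue is a $p$-adic unit. Its \emph{nebentypus} is the character $\zeta$ of $D_1$ such that $U_t$ acts by $\lambda(t)\zeta(t)$ for $t\in D_1$.

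We use the following form of Hida theory.

\begin{thm}[{\cite[\S\S2.3--2.7]{Geraghty}}]\label{HidaTheory}
There is a commutative algebra $\T$, finite and torsion-free over $\Lambda=\OO[[D_1]]$, with elements $T_w^{(j)}$ and a homomorphism $D\to\T^\times$, $t\mapsto U_t$, extending the structure map on $D_1$, such that the following hold.
\begin{enumerate}
\item[(i)] Let $\lambda$ be dominant and let $\zeta$ have finite order. The points $x:\T\to\Qpbar$ with $x|_{D_1}=\lambda\zeta$ are exactly the systems of eigenvalues of the ordinary eigenforms of nebentypus $\zeta$ in $\bigcup_mS_\lambda(m)$.
\item[(ii)] There is a continuous $n$-dimensional pseudocharacter $\mathcal T:G_F\to\T^{\rm red}$ such that $\mathcal T(\Frob_w)=a_w$ for split $w$ not above $S$, and $\mathcal T(cgc^{-1})=\epsilon(g)^{1-n}\mathcal T(g^{-1})$.
\item[(iii)] For $v\mid p$, the restriction of $\mathcal T$ to $G_{F_{\tilde v}}$ is $\sum_i\psi_{v,i}\epsilon^{1-i}$, where $\psi_{v,i}$ is the character with $\psi_{v,i}(\Art(y))=U_{t_{v,i}(y)}$.
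\end{enumerate}
\end{thm}

Parts (ii) and (iii) are obtained, as usual, by interpolating the corresponding statements at the dense set of points of regular weight and Iwahori level. The points in (i) are the \emph{arithmetic points} of weight $\lambda$. For such a point, $\rho_x$ is the semisimple representation with trace $x\circ\mathcal T$, and $\Q(x)$ is generated by the $T_w^{(j)}(x)$ and $U_p(x)$.

Call a place $w$ of $F$ \emph{good} if it does not lie above $S$ and $F_w=\Q_q$ for some prime $q$. Good places are split over $F^+$, have $q\ne p$, and have density one.

\begin{lem}\label{Rationality}
Let $\lambda$ be dominant and let $x$ run over the arithmetic points of weight $\lambda$.
\begin{enumerate}
\item[(i)] The field $\Q(x)$ is a number field, and the degree of $\Q(\mup)\Q(x)$ over $\Q(\mup,U_p(x))$ is bounded independently of $x$.
\item[(ii)] There is an integer $e\geq 0$ such that the numbers $p^eU_p(x)$ are algebraic integers of bounded house.
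\item[(iii)] Let $w$ be a good place above $q$. The numbers $q^{\|\lambda\|}a_w(x)$ are algebraic integers of bounded house, and $\sigma(a_w(x))=a_{w^c}(x)$ for every complex conjugation $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
This comes from the rational structure on $S_\lambda(m)$. We give the details in \S\ref{ProofOfRationality}.
\end{proof}

The next definition lets us prove both theorems at once.

\begin{definition}\label{Family}
Let $\lambda$ be a dominant weight and let $\Delta$ be a finite set of dominant weights. Put $\Gamma=D_1/\bigcap_{\kappa\in\Delta}\ker\kappa$. This group embeds in $(1+p\OO)^\Delta$, so it is a free $\Z_p$-module of finite rank. Map $\Lambda$ to $\OO[[\Gamma]]$ by $t\mapsto\lambda(t)[t]$. A \emph{family of type $(\lambda,\Delta)$} is a quotient $\I$ of $\T\otimes_\Lambda\OO[[\Gamma]]$ satisfying Assumption \ref{Assumption}. We let $\rho_\I:G_F\to\GL_n(\Omega)$ be the semisimple representation whose trace is the image of $\mathcal T$; it exists by \cite[Theorem 1]{Taylor}.
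\end{definition}

A Hida family is a family of type $(\lambda,\Delta)$ with $\Gamma=D_1$, for any $\lambda$ and any $\Delta$ that generates the weight lattice. In general, let $\Delta^+$ be the additive monoid generated by $\Delta$, including $0$. Each $\nu\in\Delta^+$ is a character of $\Gamma$, and the set $X_\nu$ of \S\ref{MinPoly} consists of arithmetic points of weight $\lambda+\nu$.

Let $v\mid p$, and let $g_0$ be an element of the inertia group at $\tilde v$ that lifts $\Art(1+p)$. By Theorem \ref{HidaTheory}(iii), the eigenvalues of $\rho_\I(g_0)$ are $c_i[\gamma_i]$, where $\gamma_i$ is the image of $t_{v,i}(1+p)$ in $\Gamma$, and
\begin{equation}\label{Inertia}
c_i=(1+p)^{-\sum_\tau(\lambda_{\tau,n+1-i}+i-1)},\qquad\kappa(\gamma_i)=(1+p)^{-\sum_\tau\kappa_{\tau,n+1-i}}\quad(\kappa\in\Delta).
\end{equation}
The sums run over the $\tau$ that induce $\tilde v$. The $c_i$ are pairwise distinct, so $g_0$ satisfies \eqref{Eigenvalues}.

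\subsection{Bounding the supports}
Throughout this subsection, $\I$ is a family of type $(\lambda,\Delta)$ with the following property.
\begin{equation}\label{Hypothesis}
\text{The degree of $U_p(x)$ over $\Qab$ is bounded on a dense subset of $X_0$.}
\end{equation}

\begin{lem}\label{AllWeights}
For every $\nu\in\Delta^+$ there is a $d_\nu$ such that $[\Q(\mup)\Q(x):\Q(\mup)]\le d_\nu$ for all $x\in X_\nu$.
\end{lem}

\begin{proof}
By Lemma \ref{Rationality}(ii) and Proposition \ref{Criterion}, some $p^eU_p$ is exponential. Its values on $X_\nu$ are algebraic. By Lemma \ref{Converse}, they have bounded degree over $\Q(\mup)$. Now apply Lemma \ref{Rationality}(i) in weight $\lambda+\nu$.
\end{proof}

\begin{prop}\label{Support}
There are constants $N$ and $B$ such that, for every good place $w$, the element $a_w$ is exponential, $\deg P_{a_w}\le N$, and the support of $a_w$ has at most $B$ elements.
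\end{prop}

\begin{proof}
Let $w$ be a good place above $q$, and let $\nu\in\Delta^+$. By Lemmas \ref{Rationality}(iii) and \ref{AllWeights}, Proposition \ref{Criterion} applies to $q^{\|\lambda+\nu\|}a_w$ on $X_\nu$. Since $q\in\OO^\times$, the element $a_w$ is exponential. Taking $\nu=0$ gives $\deg P_{a_w}\le N$, where $N=d_0R$. For general $\nu$ we find that
\begin{equation}\label{Denominators}
\text{the coefficients of }P_{a_w}^\nu\text{ lie in }q^{-N\|\lambda+\nu\|}\Zbar.
\end{equation}
By Lemmas \ref{FieldOfDefinition} and \ref{AllWeights}, there is a number field $K$ which contains the coefficients of $P_{a_w}^\nu$ for all good $w$ and all $\nu\in\{0\}\cup\Delta$.

Let $b[\gamma]Y^i$ be a nonzero term of $P_{a_w}$, and let $\kappa\in\Delta$. Put $e=N\|\kappa\|$ and $\beta=q^e\kappa(\gamma)$. We claim that $\beta$ is an algebraic integer of $K$, all of whose complex absolute values equal $q^e$.

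Both $b$ and $b\kappa(\gamma)$ lie in $K$, so $\beta\in K$. Applying \eqref{Denominators} with $\nu=m\kappa$ shows that $q^{N\|\lambda\|}b\beta^m$ is integral for every $m\ge0$. Hence $\beta$ is integral. Finally, let $\sigma$ be any complex conjugation, and let $b'$ be the coefficient of $[\gamma^{-1}]Y^i$ in $P_{a_{w^c}}$. By Lemma \ref{Rationality}(iii), we may apply Lemma \ref{Conjugation} to $a_w$ and $a_{w^c}$ with $u=-1$. For $\nu=0$ and $\nu=\kappa$ it gives
$$b'=\sigma(b)\qquad\text{and}\qquad b'\kappa(\gamma)^{-1}=\sigma(b\kappa(\gamma)).$$
Thus $\beta\sigma(\beta)=q^{2e}$, which proves the claim.

The ideal $(\beta)$ of $\OO_K$ divides $(q^{2e})$, so there are at most $(2e+1)^{[K:\Q]}$ possibilities for it. By Kronecker's theorem, it determines $\beta$ up to a root of unity in $K$. The number of possible values of $\kappa(\gamma)$ for a given $w$ is therefore bounded independently of $w$. By the definition of $\Gamma$, the values $\kappa(\gamma)$ for $\kappa\in\Delta$ determine $\gamma$.
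\end{proof}

\begin{prop}\label{Decomposition}
Suppose that, for some $\kappa\in\Delta$ and some $\tau$, no integer occurs more than $n_0$ times in $\kappa_\tau$. Then the restriction of $\rho_\I$ to some open normal subgroup is a sum of representations of dimension at most $n_0$.
\end{prop}

\begin{proof}
Let $N$ and $B$ be as in Proposition \ref{Support}. Consider the set $\mathcal C$ of $a\in\I$ which satisfy an equation
$$a^N+\sum_{i=0}^{N-1}\sum_{l=1}^Bb_{i,l}[\xi_l]a^i=0,\qquad b_{i,l}\in\OO,\quad\xi_l\in\Gamma.$$
It is the projection of a closed subset of the compact space $\I\times\OO^{NB}\times\Gamma^B$, so it is closed. It contains $a_w$ for every good $w$. By Chebotarev's theorem and continuity, it contains $\tr\rho_\I(g)$ for every $g\in G_F$. This verifies the first hypothesis of Proposition \ref{Words}.

Take $g_0$ as in \eqref{Inertia}, at the place induced by $\tau$. If $\gamma_i=\gamma_j$, then \eqref{Inertia} and the dominance of $\kappa$ give $\kappa_{\tau,n+1-i}=\kappa_{\tau,n+1-j}$. So the second hypothesis holds too.
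\end{proof}

\subsection{Proof of Theorem \ref{Main}}
Regard $\I$ as a family of type $(\lambda,\Delta)$, where $\Delta$ generates the weight lattice and contains a weight $\kappa$ with every $\kappa_\tau$ strictly decreasing. Then $\Gamma=D_1$, and $X_0$ is the set of arithmetic points of $\I$ of weight $\lambda$. Condition (d) is \eqref{Hypothesis}. It implies (c) by Lemma \ref{AllWeights}, and it implies (a) by Proposition \ref{Decomposition} with $n_0=1$. Clearly (c) implies (d), and (b) implies (d) by Lemma \ref{Converse}.

We show that (a) implies (b). Let $\mathcal E\subseteq\Omega^\times$ be the group of elements having a positive power of the form $b[\gamma]$, with $b\in E^\times$ and $\gamma\in\Gamma$. Suppose that $\rho_\I|_{G_M}$ is a sum of characters for a finite extension $M/F$, and let $\chi$ be one of them. The group $G_M$ contains a power of $g_0$, so $\chi(h)=h_{ii}$ for some $i$, in the notation following \eqref{Eigenvalues}. The $\I$-algebra $\I'$ spanned by the values of $\chi$ is therefore contained in $\delta^{-1}\I$. It is a domain finite over $\I$, and $\chi:G_M\to\I'^\times$ is continuous. The group $\I'^\times$ has an open pro-$p$ subgroup and finite torsion subgroup.

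View $\chi$ as a character of the finite ideles of $M$. On the units at a place not above $p$ it has finite image, so on the product of these unit groups it takes values in the torsion subgroup. On the units at a place above $p$ it takes values in $\mathcal E$, by Theorem \ref{HidaTheory}(iii) and the duality in Theorem \ref{HidaTheory}(ii). Since the class group of $M$ is finite, all values of $\chi$ lie in $\mathcal E$. Hence every eigenvalue of every $\rho_\I(g)$ lies in $\mathcal E$. By Theorem \ref{HidaTheory}(iii) again,
$$U_p=\prod_{v\mid p}\prod_{i=1}^n\psi_{v,i}(\Art(p))^{n-i}\in\mathcal E,$$
which proves (b).

Finally, suppose that $\I$ does not have CM. The points of $X_0$ with $[\Qab(U_p(x)):\Qab]\le d$ are then not dense, so their nebentypus characters are zeros of a nonzero element of $\OO[[\Gamma]]$. By Theorem \ref{Classical}(iii), they lie in finitely many sets $\{\zeta:\zeta|_C=\eta\}$ with $C\ne1$. Each such set contains a proportion $O(p^{-m})$ of the characters of order dividing $p^m$.
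\hfill\qed

\subsection{Proof of Theorem \ref{Lines}}
Take $\Delta=\{\kappa\}$, so that $\Gamma\cong\Z_p$. The points in the theorem factor through $\T\otimes_\Lambda\OO[[\Gamma]]$. Enlarge $E$ so that the irreducible components of the generic fibre of this ring are geometrically irreducible. Suppose that infinitely many of the points violate the conclusion. Then infinitely many of them factor through one quotient $\I$ by a minimal prime. They lie over infinitely many characters of $\Gamma$, and a nonzero element of $\OO[[\Gamma]]$ has finitely many zeros. So $\OO[[\Gamma]]$ injects into $\I$, the ring $\I$ is a family of type $(\lambda,\Delta)$, and \eqref{Hypothesis} holds.

By Proposition \ref{Decomposition}, there is an open normal subgroup $\mathcal H\subseteq G_F$ such that $\rho_\I|_{\mathcal H}$ is a sum of representations of dimension at most $n_0$. By the Amitsur--Levitzki theorem, the algebra of $l\times l$ matrices satisfies the standard identity of degree $2n_0$ if and only if $l\le n_0$. So a semisimple representation $\rho$ of $\mathcal H$ over an algebraically closed field of characteristic zero is such a sum if and only if
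$$\sum_{\pi\in S_{2n_0}}{\rm sgn}(\pi)\tr\rho\bigl(h_0h_{\pi(1)}\cdots h_{\pi(2n_0)}\bigr)=0\qquad\text{for all }h_0,\dots,h_{2n_0}\in\mathcal H.$$
This identity passes from $\rho_\I$ to $\rho_x$ for every point $x$ of $\I$, a contradiction.
\hfill\qed

\subsection{Proof of Lemma \ref{Rationality}}\label{ProofOfRationality}
We use the rational model of algebraic modular forms from \cite{Gross}. Let $F_0\subset\Qbar$ be the Galois closure of $F$. The group $G(F^+)\subset\GL_n(F)$ acts on $W_\lambda(F_0)$ through the embeddings $\tau$. Let $\mathcal A$ be the finite-dimensional $F_0$-vector space of functions
$$\varphi:G(\A_{F^+}^\infty)/K(m)\to W_\lambda(F_0),\qquad\varphi(hg)=h\varphi(g)\quad\text{for }h\in G(F^+).$$
The rule $\varphi(g)=g_pf(g)$ identifies $S_\lambda(m)$ with $\mathcal A\otimes_{F_0}\Qpbar$. If $K(m)tK(m)=\coprod_lt_lK(m)$, the corresponding operator sends $\varphi$ to $\sum_l\varphi(\,\cdot\,t_l)$, so it preserves $\mathcal A$. The normalizing factor in $U_p$ is an integral power of $p$. Hence $\Q(x)$ is a number field.

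For (i), choose an eigenvector in $\mathcal A\otimes_{F_0}\Qbar$ which has the nebentypus of $x$ and the eigenvalues $T_w^{(j)}(x)$ and $U_p(x)$. Let $\sigma\in\Gal(\Qbar/F_0(\mup,U_p(x)))$. The conjugate of this vector by $\sigma$ has the same weight, nebentypus and $U_p$-eigenvalue, so it is again ordinary. By Theorem \ref{HidaTheory}(i), the numbers $\sigma(T_w^{(j)}(x))$ are the values of a point of $\T$ which lies over the same character of $D_1$ as $x$. The number of such points is at most the number of generators of $\T$ as a $\Lambda$-module. That number, multiplied by $[F_0:\Q]$, is the required bound.

Next fix any embedding $\Qbar\to\C$. Since $G$ is compact at every infinite place, $W_\lambda(\C)$ has a $G(F^+)$-invariant inner product. Integrating over the compact space $G(F^+)\backslash G(\A_{F^+}^\infty)$ gives an inner product for which right translations are unitary. So $[K(m)tK(m)]$ has adjoint $[K(m)t^{-1}K(m)]$, and its norm is at most the number of cosets $t_lK(m)$. For $a_w$ and for $U_p$, this number does not depend on $m$. This bounds the houses in (ii) and (iii). The double coset defining $a_{w^c}$ is the inverse of the one defining $a_w$. Thus $a_w(x)$ and $a_{w^c}(x)$ are complex conjugates under every embedding.

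It remains to bound denominators. Let $\mathfrak l$ be a place of $F_0$ above a prime $l$. The action of $G(F^+)$ on $W_\lambda(F_{0,\mathfrak l})$ extends to $G(F^+\otimes\Q_l)$. Choose a lattice $\mathcal L$ in this space which is stable under the $l$-component of $K(1)$, and hence under that of every $K(m)$. The functions with $\varphi(g)\in g_l\mathcal L$ for all $g$ form a lattice in $\mathcal A\otimes_{F_0}F_{0,\mathfrak l}$. It is preserved by $l^e[K(m)tK(m)]$ as soon as the $l$-component of $t$ maps $l^e\mathcal L$ into $\mathcal L$.

When that component is trivial we may take $e=0$. For $U_p$ and $l=p$, some $e$ independent of $m$ works at all of the finitely many places $\mathfrak l$, which proves (ii). For $a_w$ and $l=q$, recall that $F_w=\Q_q$. The space $W_\lambda(F_{0,\mathfrak l})$ is the tensor product of an algebraic representation of $\GL_n(F_w)$, which is some $W_{\lambda_\tau}$ or its dual, and a representation of the remaining factors of $G(F^+\otimes\Q_q)$. In the first factor, choose a $\GL_n(\Z_q)$-stable lattice which is the direct sum of its weight spaces, and take $\mathcal L$ to be a tensor product. The element $\diag(q,1,\dots,1)$ acts on each weight space by $q^j$ with $|j|\le\|\lambda\|$. So $e=\|\lambda\|$ works, which proves (iii).
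\hfill\qed

\end{document}
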